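\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zero}{\textsc{Zero}}
\newcommand{\Count}{\textsc{Count}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\PPA}{\mathsf{PPA}}
\newcommand{\PPP}{\mathsf{PPP}}
\newcommand{\PLS}{\mathsf{PLS}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cnt}{\mathrm{cnt}}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}

\begin{document}
\title{The Complexity of Robust Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
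Let $f\colon X\to\R^n$ be a piecewise linear map such that every map closer to $f$ than $r$ has a zero. We determine how hard it is to find this zero when the perturbed map is given by a circuit. In every dimension, the problem is polynomial-time equivalent to a counting principle attached to a system of Diophantine equations (Theorem A). Every system occurs, already for $\dim X=4$ and $n=3$ (Theorem B).

The place of the problem among the classical classes of total search problems depends on the local solvability of the system (Theorem C). In the black-box model, it belongs to $\PPA_p$ exactly when there is no $p$-adic solution, and to $\PPAD$ or $\PPP$ exactly when there is no complex solution. For $\dim X\le 2n-3$, the complexity is determined by the order of one cohomotopy class. Beyond this range, there are robust zeros whose black-box search problem lies outside $\PPP$, $\PLS$ and every $\PPA_p$.
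\end{abstract}

\section{Introduction}
When a system of equations $f(x)=0$ is solvable for a topological reason, it stays solvable after a perturbation. Given $f\colon X\to\R^n$ and $r>0$, call $g$ an \emph{$r$-perturbation} of $f$ if $\|g-f\|<r$, and put
$$A:=\{x:\ |f(x)|\ge r\},\qquad \bar f:=f/|f|\colon A\to S^{n-1}.$$
Franek and Kr\v c\'al \cite{FK15,FK} proved that the zero sets of the $r$-perturbations depend only on $A$ and the homotopy class of $\bar f$. In particular, all of them are non-empty if and only if $\bar f$ does not extend to $X$. For $\dim X\le 2n-3$, the obstruction is a computable element $[f_{/A}]$ of the cohomotopy group $[X/A,S^n]$. For odd $n\ge3$ and $\dim X\ge 2n-2$, extendability is undecidable.

An obstruction certifies a zero but does not locate it. For the simplest obstruction, the degree, the cost of locating the zero is well understood: this is the problem of finding a Brouwer fixed point, which is complete for Papadimitriou's class $\PPAD$ \cite{Pap,CD}. Higher obstructions, however, force zeros in underdetermined systems where all degrees vanish. This leads to the following question.

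\medskip
``How hard is it to find a zero whose existence is guaranteed by homotopy theory?''
\medskip

We answer it for every fixed $f$ and $r$, in all dimensions. In the range where cohomotopy groups apply, only known complexity classes appear. Outside it, the Diophantine equations that make existence undecidable also govern the search, and they give infinitely many classes that are incomparable in the black-box model.

\section{Statement of the results.}

\heading{The search problem.}
Throughout, $X$ is a finite simplicial complex, $n\ge2$, the map $f\colon X\to\R^n$ is simplexwise linear with rational values on the vertices, $r$ is rational, and $|\cdot|$ is the $\ell_\infty$ norm. These data are fixed. We write $X_N$ for the edgewise subdivision that cuts every edge into $N$ parts (Section~\ref{s:cochains}).

An instance of $\Zero(f,r)$ consists of $k$, written in unary, and a circuit that assigns a vector $g(v)\in\Q^n$ to each vertex $v$ of $X_{2^k}$. We extend $g$ linearly. A solution is either a vertex with $|g(v)-f(v)|\ge r$, or a simplex of $X_{2^k}$ on which $g$ has a zero. The problem is total if and only if $\bar f$ does not extend to $X$.

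Reductions are polynomial-time many-one reductions, and problems are \emph{equivalent} if they reduce to each other. We use the following classes \cite{Pap}.
\begin{itemize}
\item For a prime $p$, the complete problem of $\PPA_p$ gives a directed graph of bounded degree by circuits, and a vertex whose \emph{imbalance} (outdegree minus indegree) is $1$. It asks for another vertex whose imbalance is not divisible by $p$ \cite{Hol}. One writes $\PPA=\PPA_2$.
\item For $\PPAD$, all indegrees and outdegrees are at most one, and we ask for another vertex with nonzero imbalance.
\item For $\PPP$, we ask for a collision of a map $\{0,\dots,M\}\to\{1,\dots,M\}$.
\end{itemize}
In the \emph{black-box model}, circuits are replaced by oracles, and a reduction computes each bit of the new instance, and decodes each solution, with polynomially many queries. All our reductions are black-box. All our separations are in this model and hence hold relative to a generic oracle \cite{BCEIP}; unrelativized separations would imply $\mathsf P\neq\mathsf{NP}$.

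\heading{Diophantine counting principles.}
A \emph{signed set} is a function $\sigma\colon V\to\{-1,0,1\}$ on a finite set, and its \emph{value} is $\sum_v\sigma(v)$. Disjoint union, Cartesian product and change of sign allow us to substitute signed sets into any integer polynomial.

Let $E$ be a finite system of equations $F_j(t_1,\dots,t_s)=0$ with integer coefficients. An instance of $\Count(E)$ consists of $k$, circuits for signed sets $\sigma_1,\dots,\sigma_s$ on $U=\{0,1\}^k$, and for each $j$ a circuit for a self-map $\mu_j$ of the set underlying
$$F_j(\sigma_1,\dots,\sigma_s)+U-U .$$
Here $U$ has constant sign $+1$. A solution is an index $j$ and an element $v$ of nonzero sign such that $\mu_j(\mu_j(v))\ne v$, or such that $v$ and $\mu_j(v)$ do not have opposite signs. In an instance without a solution, the values of the $\sigma_i$ satisfy $E$. Thus $\Count(E)$ is total if and only if $E$ has no integer solution.

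\begin{main}[Classification]\label{t:A}
For every $f$ and $r$ there is a system $E$ such that $\Zero(f,r)$ is equivalent to $\Count(E)$. For fixed $n$ and $\dim X$, it can be computed from $f$ and $r$. Moreover:
\begin{enumerate}
\item[(1)] $E$ is solvable in $\Z$, in $\Z[1/q]$, or in the $p$-adic integers $\Z_p$, if and only if $\bar f$ extends to a map from $X$ to the sphere, to its localization $S^{n-1}[1/q]$, or to its $p$-completion, respectively.
\item[(2)] $E$ is solvable in $\C$ if and only if some class $\xi\in H^{n-1}(X\cup_{\bar f}S^{n-1};\C)$ with $\xi^2=0$ is nonzero on $S^{n-1}$.
\end{enumerate}
\end{main}

\begin{main}[Universality]\label{t:B}
For every system $E$ and every odd $n\ge3$, there are a complex $X$ of dimension at most $2n-2$ and a map $f\colon X\to\R^n$ such that $\Zero(f,1)$ is equivalent to $\Count(E)$.
\end{main}

Together, these theorems say that robust zeros and Diophantine counting principles give exactly the same search problems up to equivalence. In particular, each of these problems is realized by three equations on a four-dimensional complex.

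\heading{A local--global law.}
The next theorem compares these problems with the classical classes. By Theorem~\ref{t:A}, it applies to every total $\Zero(f,r)$.

\begin{main}\label{t:C}
Let $E$ have no integer solution.
\begin{enumerate}
\item[(1)] If $E$ has no solution in $\Z_p$, then $\Count(E)\in\PPA_p$. Otherwise $\Count(E)$ is not in black-box $\PPA_p$.
\item[(2)] $\Count(E)$ is $\PPAD$-hard. If $E$ has no solution in $\C$, it is $\PPAD$-complete. Otherwise it is not even in black-box $\PPP$.
\item[(3)] If $E$ has a solution in $\Z[1/q]$, then $\Count(E)$ is hard for $\bigcap_{p\mid q}\PPA_p$.
\end{enumerate}
\end{main}

\begin{corollary}\label{c:stable}
Assume that $\Zero(f,r)$ is total.
\begin{enumerate}
\item[(1)] Let $\dim X\le2n-3$ and $\alpha=[f_{/A}]$, or let $(X,A)\simeq(B^m,S^{m-1})$ and $\alpha=[\bar f]\in\pi_{m-1}(S^{n-1})$. If $\alpha$ has infinite order, then $\Zero(f,r)$ is $\PPAD$-complete. If $\alpha$ has order $q$, it is complete for $\bigcap_{p\mid q}\PPA_p$.
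\item[(2)] If $n$ is even, then $\Zero(f,r)$ is complete for $\PPAD$ or for a finite intersection of classes $\PPA_p$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{c:wild}
Let $n\ge3$ be odd, and consider total problems $\Zero(f,1)$ with $\dim X\le2n-2$ in the black-box model.
\begin{enumerate}
\item[(1)] One of them lies outside $\PPP$, $\PLS$ and every $\PPA_p$.
\item[(2)] There is one such problem $Z_L$ for each Galois number field $L\ne\Q$, with the property that $Z_L$ reduces to $Z_{L'}$ if and only if $L'\subseteq L$.
\end{enumerate}
\end{corollary}

We add two remarks.
\begin{itemize}
\item Solvability in $\Z_p$ \cite{Ner} and in $\C$ is decidable. So the alternatives in Theorem~\ref{t:C} (1) and (2) can be decided in all dimensions, including those in which the existence of a robust zero cannot.
\item The cohomotopy persistence module $\Pi_f$ of \cite{FK} acquires a computational meaning. For $\dim X\le2n-3$, a robust zero can be found in black-box $\PPAD$ exactly while $r$ lies in the distinguished bar of $\Pi_f\otimes\Q$. It can be found in black-box $\PPA_p$ exactly while the distinguished element survives in $\Pi_f\otimes\Z_{(p)}$.
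\end{itemize}

\heading{Related work.}
Besides Brouwer's theorem, completeness results are known for the hairy ball theorem \cite{GH}, for Sperner's lemma on non-orientable manifolds \cite{Gri}, for Tucker's lemma \cite{ABB}, and for its versions modulo $p$ \cite{FHSZ}. These rest on degree arguments, possibly twisted by an orientation or a group action. Musin \cite{Mus} formulated Sperner-type lemmas for higher homotopy classes, but we know of no published classification of their complexity. The classes $\PPA_p$ and their intersections are studied in \cite{GKSZ,Hol}.

The complexes of Theorem~\ref{t:B} come from the undecidability proof of \v Cadek et al.\ \cite{ext-hard}. The periodicity of torsion obstructions, which underlies Lemma~\ref{l:tower}, was exploited by Vok\v r\'inek \cite{Vok}. Bounded cochains in Postnikov towers are a tool of quantitative topology \cite{CDMW}, and our shifted grids go back to Kolmogorov and Ostrand \cite{Ost}. The additional difficulty here is that every value has to be computed from a few queries.

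\heading{\it Counting.}
The ring of Section~\ref{s:ring} is a polynomial-time analogue of the Grothendieck ring of Kraj\'i\v cek and Scanlon \cite{KS}. Kraj\'i\v cek \cite{Kra} related Euler characteristics modulo $p^\nu$ to Nullstellensatz degree, and Ikenmeyer and Pak \cite{IP} used integer-valued polynomials to study counting classes. Our lower bounds use a design of Beame and Riis \cite{BR} and the gluing method of \cite{BCEIP,GHJ}.

\section{Illustrating examples.}

\heading{Homotopy groups of spheres.}
Let $f$ be the cone on a piecewise linear map $S^{m-1}\to S^{n-1}$ of class $\alpha$, and let $r=1$. The identity gives Brouwer's problem. The Hopf map $S^3\to S^2$ has infinite order and also gives a $\PPAD$-complete problem. Its suspension has order two, so finding a zero of the corresponding maps $B^5\to\R^4$ is $\PPA$-complete, although the domain is a ball and no symmetry is imposed. A generator of $\pi_6(S^3)\cong\Z/12$ gives a complete problem for $\PPA_2\cap\PPA_3$.

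\heading{The irrationality of $\sqrt2$.}
Attach a $4$-cell to $S^2_0\vee S^2_1$ along the combination $[\iota_1,\iota_1]-2[\iota_0,\iota_0]$ of Whitehead products. Choose $f$ so that $A=S^2_0$ and $\bar f$ is the identity. Finding a zero is then equivalent to $\Count(t^2=2)$, that is, to finding an error in an alleged bijective proof that some signed set has square $2$. In the black-box model, this problem is in $\PPA_p$ exactly for $p=2$ and $p\equiv\pm3\pmod 8$. It is not in $\PPP$.

\heading{A failure of the Hasse principle.}
Use the attaching map $[\iota_0,\iota_0]-5[\iota_0,\iota_1]+6[\iota_1,\iota_1]$ instead. The equation becomes $(2t-1)(3t-1)=0$, which is solvable in $\C$ and in every $\Z_p$, but not in $\Z$. Every $1$-perturbation has a zero, yet no black-box reduction to $\PPP$ or to any $\PPA_p$ finds it.

\section{The counting ring.}\label{s:ring}

\heading{Reasoning modulo a search problem.}
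Fix a search problem $Q$. All sets and algorithms below take an instance $I$ of $Q$ as an additional input, and ``polynomial'' means polynomial in $|I|$. An \emph{index set} is a set of binary strings of polynomial length with polynomial-time membership.

A polynomial-time checkable assertion about the elements of an index set holds \emph{modulo $Q$} if a solution of $I$ can be computed in polynomial time from each element that violates it. Suppose that an assertion follows, at each argument, from polynomially many computable instances of assertions that hold modulo $Q$. Then it holds modulo $Q$ too: test these instances and decode one that fails. In Sections~\ref{s:ring}--\ref{s:A}, all assertions about objects depending on $I$ are understood modulo $Q$.

\heading{Signed families.}
A \emph{signed family} over an index set $D$ is a polynomial-time function $\sigma\colon D\times V\to\{-1,0,1\}$, where $V$ is another index set. It is \emph{null} if there is a polynomial-time map that is, for each $a\in D$, a sign-reversing involution on the support of $\sigma(a,\cdot)$. Call $\sigma$ and $\sigma'$ equivalent if $\sigma-\sigma'+\tau$ is null for some null $\tau$.

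Null families are closed under sums, negatives and products with arbitrary families, and $\sigma-\sigma$ is null. So the equivalence classes form a commutative ring $R(D)$. A polynomial-time map $D'\to D$ induces a pullback $R(D)\to R(D')$ and a summation over fibres $R(D')\to R(D)$. For a one-point $D$ we write $R_Q$, or just $R$.

Suppose that $V$ is partitioned into blocks, and that the block of a given element can be listed in polynomial time. If all block sums are zero, then the family is null: in each block, match the $i$th positive element with the $i$th negative one. Consequently any family may be replaced by the family of its block sums, an integer $c$ being represented by $|c|$ entries $\pm1$. We call this \emph{grouping}. In particular, polynomially bounded polynomial-time functions $D\to\Z$ define elements of $R(D)$, compatibly with sums and products.

\begin{lemma}\label{l:ring}
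$Q$ reduces to $\Count(E)$ if and only if $E$ has a solution in $R_Q$. Further, $Q\in\PPAD$ if and only if $R_Q=0$, and $Q\in\PPA_p$ if and only if $p$ is invertible in $R_Q$.
\end{lemma}
\begin{proof}
A reduction is the same as a choice of $\sigma_i$ for which all $F_j(\sigma)+U-U$ are null. Conversely, let $F_j(\sigma)+\tau_j$ and $\tau_j$ be null. Then $F_j(\sigma)+\tau_j-\tau_j$ is null. For large $U$, the family $U-U$ consists of $\tau_j-\tau_j$ and trivially cancelling pairs. This proves the first claim.

We treat $\PPAD$ as the case $p=0$ and show that membership is equivalent to the solvability of $1+pt=0$ in $R_Q$. The sum of all imbalances in a graph is zero in $R_Q$, because every edge is counted at both ends. If $Q$ reduces to the graph problem, all terms except the given one are divisible by $p$, and we obtain $t$.

Conversely, let $1+p\sigma+U-U$ be null. Take one vertex for the summand $1$, one for each element of the support of $\sigma$, and one for each element of $U$. Every matched pair gives an edge from the vertex of its positive member to the vertex of its negative member. The imbalances are $1$, $\pm p$ and $0$, except where the involution fails. Loops and multiple edges are removed by subdivision.
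\end{proof}

A commutative ring is \emph{binomial} if it is torsion-free and $a^p\equiv a\pmod p$ for all its elements $a$ and all primes $p$; see \cite{Ell}. Examples are $\Z$, $\Z[1/q]$, $\Z_p$ and $\C$.

\begin{lemma}\label{l:binom}
Each $R(D)$ is binomial.
\end{lemma}
\begin{proof}
For an integer-valued polynomial $G$ of degree at most $d$, define
$$G(\sigma):=\sum_{W\subseteq V,\ |W|\le d}\ \ \sum_{W'\subseteq W}(-1)^{|W\setminus W'|}\,G\Big(\sum_{v\in W'}\sigma(v)\Big)\ \in R(D).$$
The inner sum would vanish for $|W|>d$. The expression is additive in $G$. For $G=t^j$ it equals $\sigma^j$, as we see by grouping $j$-tuples according to their sets of entries.

If $V$ is partitioned into listable blocks, group the sets $W$ according to the blocks that they meet. By inclusion--exclusion, $G(\sigma)$ is then given by the same formula applied to the block sums. The orbits of an involution as blocks show that adding a null family does not change $G(\sigma)$, so $G(\sigma)$ depends only on the class of $\sigma$. Blocks of $p$ equal entries show that $G(p\sigma)$ is the value of the polynomial $G(pt)$ at $\sigma$.

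Now take $G=(t^p-t)/p$. We get $\sigma^p-\sigma=pG(\sigma)$ and $G(p\sigma)=p^{p-1}\sigma^p-\sigma$. If $p\sigma=0$, the second identity reads $0=-\sigma$.
\end{proof}

\begin{lemma}\label{l:stone}
Let $R$ be any binomial ring. The ring homomorphisms $R\to\Z_p$ form a profinite set $S_p$, and evaluation identifies $R/p^a$ with the ring of locally constant functions $S_p\to\Z/p^a$.
\end{lemma}
\begin{proof}
By Stone duality, $R/p$ is the ring of locally constant functions $S\to\F_p$ on a profinite set $S$. Idempotents lift uniquely to $R/p^a$. This gives a map from the locally constant functions $S\to\Z/p^a$ to $R/p^a$. It is a map of flat $\Z/p^a$-modules that is bijective modulo $p$, so it is bijective. Letting $a$ grow identifies $S$ with $S_p$.
\end{proof}

We will use three consequences. The prime $p$ is invertible in $R$ if and only if $S_p$ is empty. Divisibility by a nonzero integer can be tested by the homomorphisms to the rings $\Z_p$. Finally, an arbitrary $\F_p$-valued function of variables in $\Z/p^a$ and $\F_p$ can be evaluated on elements of $R/p^a$ and $R/p$, naturally in $R$, and implications between equations remain valid.

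\section{Cochains on fine subdivisions.}\label{s:cochains}

\heading{Edgewise subdivision.}
Our complexes are finite and ordered, and products carry the product order. In the subdivision $K_N$, the vertices within an $i$-simplex of $K$ are the integer points $N\ge y_1\ge\dots\ge y_i\ge0$. The simplices are the chains $y^0\le\dots\le y^l\le y^0+\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. This construction is natural for order-preserving simplicial maps and commutes with products. For $0\le s<L$ we have natural order-preserving simplicial maps
$$\rho_s\colon K_{NL}\to K_N,\qquad \rho_s(y)=\lfloor (y+s\mathbf 1)/L\rfloor .$$
Each sends a vertex to a vertex of its carrier. Put $\rho:=\rho_0$. For $s\le t$, the prism between $\rho_s$ and $\rho_t$ is simplicial. It gives an operator $h_{s,t}$ on normalized cochains with $\delta h_{s,t}+h_{s,t}\delta=\rho_t^*-\rho_s^*$.

\heading{Two kinds of cochains.}
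Let $\Lambda$ be $\Z$ or $\F_p$, and let $N$ be of the form $2^{\mathrm{poly}(|I|)}$.
\begin{itemize}
\item A \emph{local} $j$-cochain is a polynomial-time function from the $j$-simplices of $K_N$ to $\Lambda$, bounded by a constant independent of $I$. Cochains that agree modulo $Q$ are identified.
\item A \emph{counted} $j$-cochain is an element of $R(D)\otimes\Lambda$, where $D$ is the set of $j$-simplices of $K_N$.
\end{itemize}
Passing to the direct limit along the maps $\rho^*$, we obtain complexes $C^*_\loc(K;\Lambda)$ and $C^*_\cnt(K;\Lambda)$. They have relative versions, exact sequences of triples, and cup products. There are natural maps
$$C^*(K;R\otimes\Lambda)\longrightarrow C^*_\cnt(K;\Lambda)\longleftarrow C^*_\loc(K;\Lambda).$$
Local cochains are what a reduction can compute. Counted cochains allow sums with exponentially many terms. The heart of the paper is the following comparison.

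\begin{proposition}\label{p:compare}
Let $(K,K')$ be a pair of complexes.
\begin{enumerate}
\item[(a)] The map $H^j(K,K';R\otimes\Lambda)\to H^j_\cnt(K,K';\Lambda)$ is bijective for all $j$.
\item[(b)] For $j\ge2$, the map $H^j_\loc\to H^j_\cnt$ has an additive section
$$\Phi\colon H^j(K,K';R\otimes\Lambda)\to H^j_\loc(K,K';\Lambda).$$
It commutes with restrictions and cup products, and it sends the class of an ordinary $\Lambda$-valued cocycle to its local class.
\item[(c)] For $\Lambda=\F_p$ and $j\ge3$, the map $H^j_\loc\to H^j_\cnt$ is bijective.
\end{enumerate}
\end{proposition}

We need three lemmas. A \emph{family} $(z_u)$ of local cochains is indexed by an index set, lives on one subdivision, has one bound, and is computable in polynomial time from $u$ and the simplex. It is \emph{sparse} if, given a simplex $\tau$, we can list in polynomial time a bounded number of indices outside which $z_u(\tau)=0$. The sum of a sparse family is a local cochain.

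Identify the indices with integers $0\le u<L$. For any family of positive degree, the family $(\rho_u^*z_u)$ is sparse. Indeed, $\rho_u$ is constant on $\tau$ unless $y_i+u+1\equiv0\pmod L$ for some coordinate $y_i$ of the first vertex of $\tau$. In the same way $(h_{u,u+1}z_u)$ is sparse, since the prism over $\tau$ collapses to a point unless some $y_i+u+1$ or $y_i+u+2$ is divisible by $L$.

\begin{lemma}[Long chains]\label{l:chain}
Let $(z_t)_{t<L}$ be a family of cocycles of degree $j\ge2$, and $(b_t)$ a family with $\delta b_t=z_{t+1}-z_t$. Then $z_0$ and $z_{L-1}$ have the same class in $H^j_\loc$.
\end{lemma}
\begin{proof}
We have
$$\rho_{t+1}^*z_{t+1}-\rho_t^*z_t=\delta\big(\rho_t^*b_t+h_{t,t+1}z_{t+1}\big).$$
All families here are sparse, since $b_t$ has positive degree. Sum over $t$. At each simplex the left side telescopes with a bounded number of nonzero terms. So $\rho_{L-1}^*z_{L-1}-\rho^*z_0$ is a local coboundary. So is $\rho_{L-1}^*z_{L-1}-\rho^*z_{L-1}=\delta h_{0,L-1}z_{L-1}$.
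\end{proof}

\begin{lemma}\label{l:sum}
Let $(z_u)$ and $(z'_u)$ be sparse families of cocycles of degree $j\ge2$. Assume that they are \emph{termwise cohomologous}: $z_u-z_u'=\delta b_u$ for a family $(b_u)$, which need not be sparse. Then their sums have the same class in $H^j_\loc$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l:chain} to the cocycles $\sum_{u<t}z_u'+\sum_{u\ge t}z_u$.
\end{proof}

\begin{lemma}\label{l:compress}
Let $a\colon(K,K')\to(T,T')$ be an order-preserving simplicial map that is homotopic, as a map of pairs, to a map into $T'$. Then $a^*=0$ on $H^j_\loc$ for $j\ge2$.
\end{lemma}
\begin{proof}
Choose a rational piecewise linear homotopy $H$, and let $z$ be a local cocycle on $(T_N,T'_N)$. For a vertex $v$ of $K_{NL}$ and $0\le t\le L'$, let $a_t(v)$ be a vertex of $T_N$ at which $H(v,t/L')$ has its largest barycentric coordinate. That coordinate is at least $1/(\dim T+1)$. For suitable exponential $L$ and $L'$, it stays positive when $v$ moves to a neighbour and $t$ changes by one.

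Thus the $a_t$ are simplicial maps of pairs and consecutive ones are contiguous. Also, $a_0$ is contiguous to $a\rho$, and the last map lands in $T'_N$. View $z$ as an alternating cochain. The prism operators of contiguous maps provide a family $(b_t)$, and Lemma~\ref{l:chain} applies to the cocycles $a_t^*z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:compare} (a)]
By induction on simplices and the five lemma, it suffices to treat a simplex $K$ with $K'=\emptyset$. The maps $\theta_t(y)=\min(y,t\mathbf 1)$, $0\le t\le N$, lead from a constant map of $K_N$ to the identity. The prisms between consecutive maps are simplicial. The sum of their prism operators is defined on counted cochains, by pullback and summation over $t$, and it is a chain homotopy between $\theta_0^*$ and the identity. Hence the counted cohomology is $R\otimes\Lambda$, concentrated in degree zero.
\end{proof}

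\begin{proof}[Proof of Proposition~\ref{p:compare} (b)]
Let $z$ be an ordinary $\Lambda$-valued cocycle of degree $j\ge2$, and $\sigma$ a signed family over a point. Define $\sigma\cdot z$ as the class of $\sum_u\sigma(u)\rho_u^*z$. By Lemma~\ref{l:sum}, any sparse family termwise cohomologous to $(\sigma(u)z)$ gives the same class. It follows that $\sigma\cdot z$ is additive in both arguments and vanishes if $z$ is exact.

It also vanishes if $\sigma$ is null, with involution $\mu$. Indeed, the cocycles $(\rho_u^*-\rho_{\mu(u)}^*)z$, for $\sigma(u)=1$, form a sparse family that is termwise cohomologous to zero. We obtain a homomorphism $\Phi$ on $R\otimes H^j(K,K';\Lambda)$. This group equals $H^j(K,K';R\otimes\Lambda)$, because $R$ is torsion-free.

In the counted complex, our sum differs from $\rho^*(\sigma\otimes z)$ by the coboundary of $\sum_u\sigma(u)h_{0,u}z$. So $\Phi$ is a section. Finally, the family $\sigma(u)\sigma'(v)\,\rho_u^*z\smile\rho_v^*z'$ is sparse, and the operators $h_{0,u}$ and $h_{0,v}$ make it termwise cohomologous to $\sigma(u)\sigma'(v)\,z\smile z'$. This proves multiplicativity.
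\end{proof}

Part (c) has a simple geometric instance. A closed curve $C$ described by a circuit bounds, modulo $2$, a surface described by a circuit, namely the symmetric square $(C\times C)/\Z_2$. The general argument uses the reduced power in the following form \cite[Chapter VII]{SE}.

Let $W$ be the $e$-skeleton of a classifying space of the cyclic group $C_p$, where $e=(p-1)j$. Let $\tilde W$ be its $C_p$-cover, and $w_l\in H^l(W;\F_p)$ the standard classes, so that $w_e\neq0$. For a pointed space $B$ and $\iota\in H^j(B,*;\F_p)$, there is a class $\mathcal P\iota$ of degree $pj$ on the pair $\tilde W\times_{C_p}(B,*)^p$. Its restriction to the diagonal $W\times(B,*)$ has the form
\begin{equation}\label{e:steenrod}
d^*\mathcal P\iota=\sum_{l\le e}w_l\times D_l\iota,\qquad\text{where } D_e\iota=c\,\iota\text{ and }c\in\F_p^\times .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:compare} (c)]
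By (b), the comparison map is onto in degrees $j$ and $j-1$. By the four lemma and induction on simplices, it suffices to prove injectivity for $(\Delta,\partial\Delta)$, where $\Delta$ is an $i$-simplex. For $i<j$ there are no cochains.

Let $i=j$. A local cochain is a sparse sum $\sum_\tau z(\tau)1_\tau$ over the top simplices of $\Delta_N$. A generic segment from $\tau$ to a fixed top simplex $\tau_0$ defines an intersection cochain with coboundary $1_\tau\mp1_{\tau_0}$, and these cochains form a family. We take $\tau_0$ with $1_{\tau_0}=\rho^*1_\Delta$. By Lemma~\ref{l:sum}, the class of $z$ lies in the image of $\Phi$. So the section $\Phi$ is onto, which proves injectivity.

Let $i>j$. We show that every local cocycle $z$ on $(\Delta,\partial\Delta)$ is exact. We may view $z$ as a simplicial map $(\Delta_N,\partial\Delta_N)\to(B,*)$, where $B$ is the standard simplicial $K(\F_p,j)$ with fundamental cocycle $\iota$. Replace $W$ by a regular neighbourhood in the interior of a cube $J^M$, where $J$ is a subdivided interval and the neighbourhood is a union of grid cubes. Put
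$$(T,T'):=\tilde W\times_{C_p}(\Delta^p,\partial(\Delta^p)).$$
Pulling back a fixed cocycle for $\mathcal P\iota$ along $\rho\times z^p$ gives a local cocycle $\mathcal Pz$ on $(T,T')$.

The pair $(T,T')$ is a disc bundle with fibre dimension $pi$. The pair $W\times(\Delta,\partial\Delta)$ is homotopy equivalent to a CW pair of dimension $e+i<pi$. So the diagonal $d$ can be deformed into $T'$, and Lemma~\ref{l:compress} shows that $d^*\mathcal Pz$ is a local coboundary.

By Lefschetz duality, choose $v\in H^{M-e}(W,\partial W;\F_p)$ such that $v\smile w_e$, extended by zero, is the standard generator $g$ of $H^M(J^M,\partial J^M;\F_p)$. For $l<e$, the extension of $v\smile w_l$ is zero for degree reasons. By \eqref{e:steenrod}, the extension of $v\smile d^*\mathcal P\iota$ is cohomologous to $c\,g\times\iota$ on $(J^M,\partial J^M)\times(B,*)$. Pull this relation back along $\rho\times z$. We find that $g\times z$ is a local coboundary.

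It remains to see that multiplication by the generator of $H^1(J,\partial J)$ is injective on $H^l_\loc(K,K')$, for every pair and every $l\ge2$. Up to sign, it is the connecting map of the triple
$$\big(J\times K,\ \ \partial J\times K\cup J\times K',\ \ 0\times K\cup J\times K'\big).$$
The preceding term $H^l_\loc(J\times K,\,0\times K\cup J\times K')$ vanishes by Lemma~\ref{l:compress}. Applying this $M$ times shows that $z$ is exact.
\end{proof}

\section{Proof of Theorem A}\label{s:A}
Let $Y$ be a rational triangulation of the unit sphere of $|\cdot|$. Triangulate $(X,A)$, and glue to $X$ the simplicial mapping cylinder of a simplicial approximation $A\to Y$ of $\bar f$. We get a complex $K\simeq X\cup_{\bar f}S^{n-1}$ containing $Y$ as a full subcomplex. Let $m=\dim K$. We will prove, for every search problem $Q$, that
\begin{equation}\label{e:main}
Q\text{ reduces to }\Zero(f,r)\iff E\text{ has a solution in }R_Q .
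\end{equation}
By Lemma~\ref{l:ring}, the same problems then reduce to $\Zero(f,r)$ and to $\Count(E)$, so the two are equivalent.

\heading{The system $E$.}
A \emph{tower} is a list of equations for cochains of the following shape:
$$\delta x=0,\qquad \delta w=x\smile x,\qquad \delta c_i=\kappa_i\quad(i=1,\dots,l).$$
Here $x$ and $w$ are integral, of degrees $n-1$ and $2n-3$, and $w$ is present only for odd $n$. Each $c_i$ has degree $d_i\ge n$ and coefficients in some $\F_{p_i}$. The value of $\kappa_i$ on a simplex is a fixed function of the values on its faces of $x$ and $w$ modulo $p_i^a$, and of the earlier $c$'s with the same prime. This function is required to be a normalized cocycle on the simplicial set of solutions of these earlier equations, taken with $x,w$ over $\Z/p_i^a$.

The solutions on standard simplices form a Kan complex $P$, and solutions on $K$ are simplicial maps $K\to P$. By Lemmas~\ref{l:binom} and~\ref{l:stone}, the equations also make sense for cochains over any binomial ring, for counted cochains, and for local cochains. In each case the right side of an equation is a cocycle whenever the earlier equations hold.

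\begin{lemma}\label{l:tower}
There is a tower with a solution $u_Y\colon Y\to P$ that is $(m+1)$-connected as a map. It depends, up to the triangulation of $Y$, only on $m$ and $n$.
\end{lemma}
\begin{proof}
Start with the space $P_0$ defined by $x$ and $w$. Map $Y$ to it by a fundamental cocycle and $w=0$. For $n=2$ this is an equivalence. For $n\ge3$ it is a rational equivalence by Serre's theorem. It is bijective on $\pi_{n-1}$ and onto on $\pi_n$; for $n=3$, the latter holds because the Hopf map has Hopf invariant one. So the homotopy fibre has finite homotopy groups, which vanish below degree $n$. Refine the Moore--Postnikov tower to principal fibrations with fibres $K(\F_p,d)$, $d\ge n$.

We show by induction that the $k$-invariants have the required form. Consider one with coefficients in $\F_p$. The earlier stages at other primes have $\F_p$-acyclic fibres, so they can be omitted without changing cohomology modulo $p$. By Cartan's computation \cite{Car},
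$$H^*(K(\Z,j);\F_p)=\varinjlim_a H^*(K(\Z/p^a,j);\F_p).$$
By the Serre spectral sequence, the same holds for the remaining tower and its reductions modulo $p^a$. So the $k$-invariant comes from a cocycle on one of these reductions. Finitely many stages suffice.
\end{proof}

From now on, a solution on $K$ is required to extend $u_Y$. The unknowns of $E$ include the values of $x$ and $w$ on the simplices outside $Y$, and its first equations are $\delta x=0$ and $\delta w=x\smile x$. For each prime $p$ in the tower, let $G_p$ be the finite set of pairs $(x,w)$ modulo $p^a$ that can be completed by the $c_i$ with $p_i=p$. By Lucas' theorem, there is an integer-valued polynomial $H_p$ that is divisible by $p$ exactly when its argument reduces into $G_p$. Add an unknown $t_p$ and the equation $H_p(x,w)=p\,t_p$, with denominators cleared. This defines $E$, and it is computable once the tower is fixed.

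Let $R$ be any binomial ring. By Lemma~\ref{l:stone}, the equation for $t_p$ is solvable in $R$ if and only if every homomorphism $R\to\Z_p$ sends $(x,w)$ into $G_p$. In that case we can choose the $c_i$ as locally constant functions on $S_p$, and conversely. Therefore
\begin{equation}\label{e:tower}
E\text{ is solvable in }R\iff\text{the tower has a solution on $K$ over }R .
\end{equation}
Passing from $\Z$ to $R$ replaces the fibres $K(\Z,j)$ and $K(\F_p,j)$ of $P$ by $K(R,j)$ and $K(R/p,j)$. For $R=\Z[1/q]$ and $R=\Z_p$, this produces the localization and the $p$-completion of $P$, by the fibre lemmas of \cite{BK}. This proves statement (1) of the theorem. For $R=\C$ the $c_i$ disappear, and we get statement (2).

\heading{From reductions to local solutions.}
A \emph{$Q$-map} between compact rational polyhedra is an algorithm that sends rational points $y$ to rational points $a(y)$ and satisfies
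$$|a(y)-a(y')|\le2^{\mathrm{poly}(|I|)}\,|y-y'|\quad\text{modulo }Q .$$
Running times are polynomial in $|I|$ and the length of the points. A \emph{$Q$-homotopy} is a $Q$-map on a cylinder. These maps include the rational piecewise linear maps, and they can be composed and glued along subpolyhedra. Hence they have the homotopy extension property.

\begin{lemma}\label{l:local}
The following are equivalent.
\begin{enumerate}
\item[(i)] $Q$ reduces to $\Zero(f,r)$.
\item[(ii)] There is a $Q$-map $K\to Y$ whose restriction to $Y$ is $Q$-homotopic to the identity.
\item[(iii)] The tower has a local solution on $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By homotopy extension, (ii) holds if and only if $\bar f$ extends to a $Q$-map $X\to Y$.

\heading{(i) implies (ii):} Modulo $Q$, the map $g$ produced by the reduction is an $r$-perturbation with no zero. Its values at the vertices have polynomial length. Hence $|g|$ and $r-|g-f|$ are at least $2^{-\mathrm{poly}(|I|)}$ on each simplex. So $g/|g|$ is a $Q$-map. On $A$, the normalized straight-line homotopy is a $Q$-homotopy between it and $\bar f$.

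\heading{(ii) implies (i):} Choose a rational $0<r'<r$ so close to $r$ that $A'=\{|f|\ge r'\}$ deformation retracts onto $A$. By homotopy extension there is a $Q$-map $a\colon X\to Y$ equal to $f/|f|$ on $A'$. Put
$$\varepsilon=(r-r')/2,\qquad g=\max(|f|-r',\varepsilon)\cdot a .$$
Then $|g-f|\le r'+\varepsilon<r$ and $|g|\ge\varepsilon$. Sample $g$ on $X_N$, for an exponential $N$ so large that the values at adjacent vertices differ by less than $\varepsilon$. The interpolation has no zero modulo $Q$, which is the required reduction.

\heading{(ii) implies (iii):} We may assume that the $Q$-map $a$ is the identity on $Y$. For large $N$, define $\alpha\colon K_N\to Y$ as $\rho$ on the vertices of $Y_N$. Send any other vertex $v$ to a vertex with the largest barycentric coordinate at $a(v)$. As in Lemma~\ref{l:compress}, this is simplicial. For a simplex meeting $Y$, all images lie in the carrier of its face in $Y$.

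Let $\hat Y$ be the simplicial set of all sequences of vertices that span a simplex of $Y$. The inclusion $Y\subseteq\hat Y$ is a homotopy equivalence, so $u_Y$ extends to $\hat Y$. The composite $K_N\to\hat Y\to P$ is a local solution.

\heading{(iii) implies (ii):} Since local cochains are bounded, a local solution $u$ maps $K_N$ into a fixed finite simplicial subset $B\subseteq P$ of dimension at most $m$. By Lemma~\ref{l:tower}, there is a map $h\colon|B|\to Y$ with $hu_Y\simeq\mathrm{id}$. By relative simplicial approximation, applied to one simplex at a time, we can make $h$ rational piecewise linear on each simplex of $B$. Then $hu$ is a $Q$-map. On $Y$ it equals $hu_Y\rho$, and $\rho$ is $Q$-homotopic to the identity along straight lines.
\end{proof}

\heading{From local solutions to solutions over $R_Q$.}

\begin{lemma}\label{l:exchange}
Consider a counted solution, or an ordinary solution over a binomial ring. If one component is changed by $\delta b$, where $b$ vanishes on $Y$, then the later components can be changed so that we again have a solution.
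\end{lemma}
\begin{proof}
Pull the solution back to $K\times[0,1]$. Add to the chosen component the coboundary of the cochain that equals $b$ on $K\times1$ and zero elsewhere. Keep the later components on $K\times0\cup Y\times[0,1]$. They extend to the cylinder one after another, because the relative cohomology vanishes; in the counted case this is Proposition~\ref{p:compare} (a). Now restrict to $K\times1$.
\end{proof}

\begin{lemma}\label{l:final}
The tower has a local solution on $K$ if and only if it has a solution over $R_Q$.
\end{lemma}
\begin{proof}
Both kinds of solutions give counted solutions. Let $\mathcal C$ stand for the ordinary cochains over $R_Q$ or for the local cochains. We convert a counted solution to $\mathcal C$ one component at a time.

Suppose that the components before $c$ come from $\mathcal C$. The equation for $c$ is $\delta c=\kappa$, with $\kappa$ in $\mathcal C$. Let $c_0$ be the prescribed cochain on $Y$, extended by zero. The \emph{obstruction} is the class of $\kappa-\delta c_0$ in the $\mathcal C$-cohomology of $(K,Y)$, and it maps to zero in $H_\cnt$. Assume that
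\begin{itemize}
\item the obstruction vanishes, and
\item the $\mathcal C$-cohomology of $(K,Y)$ maps onto $H_\cnt$ in the degree of $c$.
\end{itemize}
Then we can solve $\delta c'=\kappa$ in $\mathcal C$, with the prescribed values on $Y$, so that $c-c'$ is a relative counted coboundary. By Lemma~\ref{l:exchange} we may replace $c$ by $c'$.

For ordinary cochains, both assumptions always hold by Proposition~\ref{p:compare} (a). This proves one direction.

For the other direction, start with a solution $(x,w,c_1,\dots,c_l)$ over $R_Q$. If $n=2$, there is only $x$. Its obstruction is an ordinary integral class of degree two that vanishes over $R_Q$. It then vanishes in $H^2_\loc$, by Proposition~\ref{p:compare} (b), and we are done.

Let $n\ge3$. Choose a local cocycle $x'$ representing the absolute class $\Phi[x]$. Its restriction to $Y$ is cohomologous to the prescribed cocycle, so after adding a coboundary the two are equal. The counted cocycle $x-x'$ is exact. It is relatively exact as well, because $H^{n-2}(Y;R_Q)=0$. By Lemma~\ref{l:exchange} we may replace $x$ by $x'$.

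If $n$ is odd, multiplicativity gives $[x'\smile x']=\Phi([x]^2)=0$. A local primitive of $x'\smile x'$ vanishes on $Y$, since $2n-3>\dim Y$. So the obstruction for $w$ vanishes, and the second assumption holds by (b). For the components $c_i$, both assumptions hold by (c).
\end{proof}

Lemmas~\ref{l:local} and~\ref{l:final} together with \eqref{e:tower} prove \eqref{e:main}, and with it Theorem~\ref{t:A}. \qed

\section{Proof of Theorem B}
We may assume that $E$ is quadratic, since introducing unknowns for products does not change solvability in any ring. Write its equations as
$$q_j(t)=\sum_{0\le i\le k\le s}a^j_{ik}t_it_k=0,\qquad t_0=1 .$$
Take a wedge of $(n-1)$-spheres with fundamental classes $\iota_0,\dots,\iota_s$. For each $j$, attach a $(2n-2)$-cell along $\sum a^j_{ik}[\iota_i,\iota_k]$. Let $X$ be a triangulation of this homotopy type in which the $0$th sphere is a full subcomplex identified with $Y$.

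Let $f$ be the inclusion $Y\subseteq\R^n$ on $Y$, and zero on all other vertices. For $r=1$ we have $A=Y$ and $\bar f=\mathrm{id}$, so we may take $K=X$ in Section~\ref{s:A}. By Lemma~\ref{l:ring}, \eqref{e:main} and \eqref{e:tower}, it suffices to show that $E$ and the tower are solvable over the same binomial rings $R$.

Let $x_i$ and $y_j$ be the cohomology classes dual to the cells. For suitable orientations, the standard formula for the cup products defined by Whitehead products gives
$$\Big(\sum_it_ix_i\Big)^2=2\sum_jq_j(t)\,y_j .$$
Since $R$ is torsion-free, a solution of the tower yields a solution of $E$.

Conversely, let $t$ solve $E$ in $R$. Choose a cocycle $x$ of class $\sum t_ix_i$ with the prescribed restriction to $Y$, and a primitive $w$ of $x\smile x$. Fix a homomorphism $\chi\colon R\to\Z_p$. Map the wedge to the $p$-completed sphere with degrees $\chi(t_i)$. The $j$th attaching map goes to $q_j(\chi(t))[\iota,\iota]=0$, so the map extends to $K$. This gives a solution of the tower over $\Z_p$ whose first component is cohomologous to $\chi(x)$.

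The groups $H^{n-2}(Y)$ and $H^{2n-3}(K,Y)$ vanish. So two applications of Lemma~\ref{l:exchange} turn the first two components into $\chi(x)$ and $\chi(w)$. Thus every $\chi$ sends $(x,w)$ into $G_p$, and the tower is solvable over $R$. \qed

\section{Proof of Theorem C}

\heading{Membership and hardness.}
For $Q=\Count(E)$, the binomial ring $R_Q$ contains a solution of $E$. If $E$ has no solution in $\Z_p$, there is no homomorphism $R_Q\to\Z_p$, so $p$ is invertible and $Q\in\PPA_p$. If $E$ has no complex solution, Hilbert's Nullstellensatz puts a nonzero integer in the ideal of $E$. This integer vanishes in the torsion-free ring $R_Q$, so $R_Q=0$ and $Q\in\PPAD$.

Every system is solvable in the zero ring, so every problem in $\PPAD$ reduces to $\Count(E)$. For $Q\in\bigcap_{p\mid q}\PPA_p$, there is a homomorphism $\Z[1/q]\to R_Q$, which proves (3). It remains to prove the two lower bounds.

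\heading{A $p$-adic solution excludes $\PPA_p$.}
By a \emph{fact} about a partial matching we mean a statement ``$z$ is matched to $z'$'' or ``$z$ is unmatched''. The following construction is in essence due to Beame and Riis \cite{BR}.

\begin{lemma}\label{l:BR}
For each $\ell\ge0$ there are a signed set $Z_\ell$ with $(p+2)^\ell$ elements and value $p^\ell$, and an indexed family $\Omega_\ell$ of sign-reversing partial matchings of $Z_\ell$, with the following properties. First, $|\Omega_\ell|\equiv1\pmod p$. Second, let $H$ be a set of fewer than $2^\ell$ facts, at least one of which says that an element is unmatched. Then the number of members of $\Omega_\ell$ satisfying $H$ is divisible by $p$.
\end{lemma}
\begin{proof}
For $\ell=0$ take one positive element. For the inductive step, replace each $u\in Z_\ell$ by a block. It consists of elements $(u,c)$, $c\in\Z/(p+1)$, with the sign of $u$, and one element $(u,*)$ with the opposite sign. A new matching is given by $\omega\in\Omega_\ell$ and any function $a\colon Z_\ell\to\Z/(p+1)$. It matches $(u,*)$ with $(u,a(u))$. For $uu'\in\omega$ and $i\ne0$, it matches $(u,a(u)+i)$ with $(u',a(u')+i)$. The number of choices is $1$ modulo $p$.

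Each satisfiable fact about the new matching amounts to a condition on $a$ and at most one fact about $\omega$. Let $\bar H$ be the set of facts about $\omega$ obtained from $H$. The number we want is the number of $\omega$ satisfying $\bar H$ times a number of functions $a$. We may assume that the facts in $\bar H$ concern disjoint sets of blocks, as otherwise the first factor is zero.

Suppose that the blocks of some fact in $\bar H$ are touched by only one fact of $H$. The condition on these blocks is either $a(u)\ne c$, or $c-a(u)=c'-a(u')\ne0$. Both have exactly $p$ solutions, so the second factor is divisible by $p$. In the remaining case $|\bar H|\le|H|/2<2^\ell$, and the first factor is divisible by $p$ by induction.
\end{proof}

Approximate a solution of $E$ in $\Z_p$ by integers $0\le t_i<p^\ell$. Then $F_j(t)=m_jp^\ell$ with $|m_j|\le2^{O(\ell)}$. For a suitable $k=O(\ell)$, fix signed sets $\sigma_i$ with values $t_i$, and choose $|m_j|$ disjoint copies of $\pm Z_\ell$ inside $F_j(\sigma)+U-U$, with the sign of $m_j$. The rest has value zero, and we match it in a fixed way. Each $\omega\in\Omega_\ell$, used on all copies, defines an instance in which the unmatched elements are fixed by $\mu_j$. These elements are the only solutions, and each query reveals at most one fact about $\omega$.

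Assume a black-box reduction to $\PPA_p$. For every $\omega$, the imbalances of the vertices other than the given one add up to $-1$. Summed over $\Omega_\ell$, they add up to $-1$ modulo $p$.

Now fix such a vertex $v$. A decision tree of depth polynomial in $k$ computes its imbalance and, if this is nonzero modulo $p$, decodes a solution and queries $\mu_j$ at it. Each leaf with such an imbalance is described by facts that include an unmatched element. For large $\ell$ there are fewer than $2^\ell$ of them, so the number of $\omega$ reaching the leaf is divisible by $p$. Thus $v$ contributes zero modulo $p$, a contradiction.

\heading{A complex solution excludes $\PPP$.}
Let $\alpha\in\C^s$ solve $E$, and write $|U|=4h$. Fix each $\sigma_i$ to be $-1$ on one quarter of $U$ and $0$ on another. On the remaining $2h$ elements it takes unknown values in $\{0,1\}$. The numbers of positive and negative elements of $F_j(\sigma)+U-U$ are polynomials in the numbers of ones. Substitute $h+\alpha_i$ for these numbers. Since $F_j(\alpha)=0$, the two polynomials take the same value $L_j$. Its real part is at least $4h$, and its argument is $O(1/h)$.

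A \emph{complete answer} to a query $\sigma_i(u)$ is its value. A complete answer to a query $\mu_j(v)$ first gives the values that determine the sign of $v$. If the sign is zero, it sets $\mu_j(v)=v$. Otherwise it names a partner $v'$, gives the values $1$ that make the sign of $v'$ opposite, and sets $\mu_j(v)=v'$ and $\mu_j(v')=v$.

A \emph{condition} is a consistent union of complete answers, and its \emph{size} is the number of assigned queries. If a condition assigns $\mu_j(v)$, then $v$ is not a solution of any instance extending it. Suppose that a condition $\gamma$ contains $a_i$ ones and $b_i$ zeros of $\sigma_i$, and $e_j$ matched pairs of $\mu_j$. Using falling factorials, define
$$\mathrm{wt}(\gamma)=\prod_i\frac{(h+\alpha_i)_{a_i}\,(h-\alpha_i)_{b_i}}{(2h)_{a_i+b_i}}\ \prod_j\frac1{(L_j)_{e_j}} .$$
We consider only conditions of size at most $ch$, for a small constant $c>0$. Each linear factor then has argument $O(1/h)$, so $\mathrm{Re}\,\mathrm{wt}(\gamma)>0$.

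For every query, $\mathrm{wt}(\gamma)$ is the sum of $\mathrm{wt}(\gamma\cup\beta)$ over its complete answers $\beta$ consistent with $\gamma$. This is immediate for $\sigma$-queries. For the choice of a partner, note that for integer $\alpha_i$ the first product is the probability of the $\sigma$-part of $\gamma$ when the $h+\alpha_i$ ones are placed at random. The number of available partners is always the corresponding size polynomial minus $e_j$. This is a polynomial identity in the $\alpha_i$, so it holds for our $\alpha$ too, and the factor $L_j-e_j$ cancels. By induction, for every shallow decision tree that receives complete answers,
\begin{equation}\label{e:tree}
\mathrm{wt}(\gamma)=\sum_{\text{leaves $\beta$ consistent with }\gamma}\mathrm{wt}(\gamma\cup\beta).
\end{equation}

Next, let $\Gamma$ be a family of pairwise inconsistent conditions of size at most $d$, where $d^2$ is small compared with $h$. We claim that
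\begin{equation}\label{e:packing}
\sum_{\gamma\in\Gamma}\mathrm{Re}\,\mathrm{wt}(\gamma)\le1 .
\end{equation}
Build a tree in rounds. In each round, pick a member of $\Gamma$ consistent with the answers so far, if there is one, and ask all its queries. Any other member that was still consistent disagrees with it on a query not yet answered, so one more of its queries is answered in this round. After $d$ rounds, each leaf contains every member of $\Gamma$ consistent with it, and there is at most one such member. The leaves have size $O(d^2)$. Now \eqref{e:packing} follows from \eqref{e:tree} and positivity.

Assume a black-box reduction to $\PPP$. The image of each of the $M+1$ pigeons is computed by a tree of depth polynomial in $k$, whose leaves have total weight $1$. Two leaves that send different pigeons to the same hole are inconsistent. Otherwise we could extend their union by decoding the collision and querying the decoded element. We would obtain a condition on which the decoded element is not a solution. So \eqref{e:packing} applies to the leaves leading to each hole. Summing over the holes gives $M+1\le M$, a contradiction. This completes the proof of Theorem~\ref{t:C}. \qed

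\begin{proof}[Proof of Corollary~\ref{c:stable}]
(1) Let $R$ be $\Z[1/q]$ or $\Z_p$. We claim that $E$ is solvable in $R$ if and only if $\alpha\otimes1=0$. For a ball, this is Theorem~\ref{t:A} (1). For $\dim X\le2n-3$, the map $S^{n-1}\to\Omega S^n$ is $(2n-3)$-connected, also after localization or completion. So we may extend into the loop space instead, and there the only obstruction is the image of $[f_{/A}]$ in $[X/A,S^n]\otimes R$.

If $\alpha$ has order $q$, then $E$ is solvable in $\Z[1/q]$ and in no $\Z_p$ with $p\mid q$, and Theorem~\ref{t:C} applies. If $\alpha$ has infinite order, then $E$ is solvable in no $\Z_p$. It then has no complex solution either. Indeed, there would be a solution in a number field, and this gives solutions in $\Z_p$ for infinitely many $p$.

(2) For even $n$, the system consists of linear equations for $x$ and congruence conditions at finitely many primes. If it has no complex solution, the problem is $\PPAD$-complete. Otherwise there are only finitely many primes $p$ without a solution in $\Z_p$; let $q$ be their product. By the Smith normal form, the linear equations are solvable in $\Z[1/q]$. By the Chinese remainder theorem, we can also meet the congruences at the primes not dividing $q$. So $E$ is solvable in $\Z[1/q]$, and Theorem~\ref{t:C} applies again.
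\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wild}]
By Theorem~\ref{t:B}, it suffices to give systems of equations. For (1), take $(2t-1)(3t-1)=0$ and apply Theorem~\ref{t:C}. The problem is outside black-box $\PLS$ because it is $\PPAD$-hard and black-box $\PPAD$ is not contained in black-box $\PLS$ \cite{Mor}.

For (2), take the equation $F_L(t)=0$, where $F_L$ is the minimal polynomial of an algebraic integer $\theta$ generating $L$. It is solvable in $\Z_p$ if and only if $p$ splits completely in $L$. If $L'\not\subseteq L$, then by Chebotarev's theorem some prime $p$ splits completely in $L$ but not in $L'$. So $Z_{L'}\in\PPA_p$ while $Z_L$ is not in black-box $\PPA_p$, and there is no reduction.

If $L'\subseteq L$, then $F_{L'}$ has a root $G(\theta)/b$ with $G\in\Z[t]$ and $b\in\Z$. Let $a$ be a root of $F_L$ in a binomial ring $R$. Under any homomorphism $\chi\colon R\to\Z_p$, the number $G(\chi(a))/b$ is a root of the monic polynomial $F_{L'}$, so it is integral. By Lemma~\ref{l:stone}, $b$ divides $G(a)$ in $R$. The quotient is a root of $F_{L'}$ because $R$ is torsion-free. Lemma~\ref{l:ring} now gives the reduction.
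\end{proof}

\end{document}
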